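\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{label=\itshape\alph*),topsep=3pt,itemsep=3pt,parsep=1pt}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Pr{{\mathbb P}}
\def\E{{\mathbb E}}
\def\EE{{\mathbf E}}
\def\one{{\mathbf 1}}
\def\eps{\varepsilon}
\def\Bad{{\mathcal B}}
\def\Typ{{\mathcal T}}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\kl}{kl}
\DeclareMathOperator{\logit}{logit}
\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{df}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}
\newtheorem*{keywords}{Keywords}

\begin{document}

\title{Scaling limits for the widest threshold windows:\\
How slowly can a transitive Boolean function flip?}
\author{Claude}
\date{Autonomous unpublished manuscript}
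\maketitle

\begin{abstract}
Let $T_n$ be the density at which a monotone and transitive Boolean function of $n$ bits flips from $0$ to $1$. Ahlberg and Steif showed that every probability measure is a limit of $a_n(T_n-\frac12)$ when $\log n\ll a_n\ll\sqrt n$. We find all limits at the two remaining scales. For $a_n=\sqrt n$ they are the Gaussian convolutions. For $a_n=\log n$ they are exactly the monotone contractions of two independent Gumbel variables, which are the flip times of tribes and of reversed tribes. The proof also gives the asymptotically optimal constants in the theorems of Kahn, Kalai and Linial and of Friedgut and Kalai. In particular, every balanced Boolean function has a bit of influence at least $(1-o(1))\log n/n$, the value attained by tribes.

\begin{keywords}
Boolean functions; sharp thresholds; influences; tribes; random restrictions
\end{keywords}
\end{abstract}

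\section{Introduction}

A monotone function of many bits, none of which plays a special role, cannot change its typical value slowly. Kahn, Kalai and Linial~\cite{KKL} proved that a balanced Boolean function of $n$ bits has a bit of influence at least of order $\log n/n$. Friedgut and Kalai~\cite{FK} deduced that the threshold window of a transitive function has width $O(1/\log n)$; see also Talagrand~\cite{Tal}. The tribes function of Ben-Or and Linial~\cite{BL} shows that both orders are correct. Larger symmetry groups force narrower windows, and the conjectured orders for graph and hypergraph properties have recently been announced in~\cite{OAI}.

The shape of the window was studied by Ahlberg and Steif~\cite{AS}, whose setting we adopt. Let $\xi_1,\ldots,\xi_n$ be independent and uniform on $[0,1]$, and let $\eta_q=(\one\{\xi_i\le q\})_{i\le n}$, which has the product law $\Pr_q$. The \emph{flip time} of a monotone function $f_n:\{0,1\}^n\to\{0,1\}$ is
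$$
T_n:=\min\{q:f_n(\eta_q)=1\}.
$$
The function is \emph{transitive} if it is invariant under a transitive group of permutations of the bits. By~\cite[Theorem~3]{AS}, whose transitive part is joint with Martinsson, every probability measure on $\R$ is the limit of $a_n(T_n-\frac12)$ for some monotone transitive sequence, provided that $\log n\ll a_n\ll\sqrt n$. By~\cite[Proposition~4]{AS}, a nondegenerate limit requires $c\log n\le a_n\le C\sqrt n$. That proposition also gives a necessary condition at each endpoint: the support is an interval at scale $\log n$, and the limit is absolutely continuous at scale $\sqrt n$. Our aim is to say exactly what happens at the endpoints.

\begin{notation}
Logarithms are natural, and $\iota(z):=z\log(1/z)$. For a function $\varphi$ on a cube, $D_i\varphi$ is its value with bit $i$ set to $1$ minus its value with bit $i$ set to $0$. We write $\Inf_i^q(\varphi):=\E_q|D_i\varphi|$ and $\Inf^q(\varphi):=\sum_i\Inf_i^q(\varphi)$. Given $p\in(0,1)$, we set
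$$
\alpha:=1/\iota(p)\quad\text{and}\quad\beta:=1/\iota(1-p).
$$
\end{notation}

\subsection{Limiting behavior at the extreme scales}

Let $X$ and $Y$ be independent, with
$$
\Pr(X>t)=\exp(-e^{\alpha t})\quad\text{and}\quad\Pr(Y\le t)=\exp(-e^{-\beta t}).
$$
These are the limits, at scale $\log n$, for tribes and reversed tribes with threshold at $p$.

\begin{df}
A function $\Theta:\R^2\to\R$ is a {\bf monotone contraction} if it is nondecreasing in each variable and $\Theta(x+h,y+h)\le\Theta(x,y)+h$ for all $h\ge0$.
\end{df}

\begin{thm}\label{thm:main}
Let $b_n\to p\in(0,1)$ and let $\mu$ be a probability measure on $\R$.
\begin{enumerate}
\item There are monotone transitive $f_n:\{0,1\}^n\to\{0,1\}$ for which $(\log n)(T_n-b_n)$ converges in distribution to $\mu$ if and only if $\mu$ is the law of $\Theta(X,Y)$ for a monotone contraction $\Theta$.
\item There are monotone transitive $f_n:\{0,1\}^n\to\{0,1\}$ for which $\sqrt n\,(T_n-b_n)$ converges in distribution to $\mu$ if and only if $\mu$ is the convolution of a probability measure with the centered Gaussian of variance $p(1-p)$.
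\end{enumerate}
In both parts the necessity also holds for convergence along a subsequence.
\end{thm}

Together with~\cite{AS}, this identifies the possible limits for transitive functions at every scale. Part~\emph{b)} and the constructions are elementary. Nearly all of the work goes into the necessity in part~\emph{a)}.

\subsection{Optimal constants}

The best constant that we know of in the theorem of Kahn, Kalai and Linial is due to Falik and Samorodnitsky~\cite{FS} and Rossignol~\cite{Ros}. They proved that a Boolean function of mean $y$ under $\Pr_{1/2}$ has a bit of influence at least $(2-o(1))\,y(1-y)\log n/n$. For balanced functions this is half of the value for tribes. We close the gap for every mean and, for monotone functions, for every density. Let
$$
J_p(y):=\min\{\alpha\,\iota(1-y),\ \beta\,\iota(y)\}.
$$

\begin{thm}\label{thm:KKL}
Fix $p\in(0,1)$. Let $f:\{0,1\}^n\to\{0,1\}$ be monotone, or arbitrary if $p=\frac12$, and let $y=\E_pf\in(0,1)$.
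\begin{enumerate}
\item If $\Inf_i^p(f)\le e^{-L}$ for all $i$, then $\Inf^p(f)\ge(1-o(1))\,J_p(y)\,L$ as $L\to\infty$.
\item $\max_i\Inf^p_i(f)\ge(1-o(1))\,J_p(y)\,\dfrac{\log n}{n}$ as $n\to\infty$.
\end{enumerate}
The $o(1)$ terms are uniform in $f$, and $J_p(y)$ is best possible for every $p$ and $y$. In particular, the optimal constant for balanced functions is $J_{1/2}(\frac12)=1$.
\end{thm}

Let $w_\eps(f)$ be the distance between the $\eps$-quantile and the $(1-\eps)$-quantile of the flip time of $f$. For monotone transitive $f$, Rossignol~\cite{Ros} proved that $w_\eps(f)\le(1+o(1))\log\frac{1-\eps}\eps/\log n$. He asked for the optimal bound when the threshold is at $\frac12$. The next result answers this at every location.

\begin{thm}\label{thm:width}
Fix $\eps\in(0,\frac12)$ and let $c_\eps:=\log\frac{\log\eps}{\log(1-\eps)}$.
\begin{enumerate}
\item If the $f_n$ are monotone and transitive and the median of $T_n$ tends to $p\in(0,1)$, then
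$$
\limsup_{n\to\infty}\,(\log n)\,w_\eps(f_n)\le c_\eps\max\{\iota(p),\iota(1-p)\},
$$
and equality is attained for some such sequence.
\item The maximum of $w_\eps(f)$ over all nonconstant monotone transitive functions of $n$ bits is $(1+o(1))\,c_\eps/(e\log n)$.
\end{enumerate}
\end{thm}

All three theorems rest on Proposition~\ref{prop:split}. Roughly, after a random restriction the bits fall into disjoint blocks, each of which affects the function only on a rare event. A block either pushes the function up, like a tribe, or pushes it down, like a reversed tribe. The edge-isoperimetric inequality, which has the right constant, can then be applied block by block.

Several ingredients have precedents. The constructions of Section~\ref{s.examples} develop two devices from~\cite{AS}: a total order on short words, and the use of the number of ones as a clock. Random restrictions were used to reprove the theorem of Kahn, Kalai and Linial in~\cite{KKKMS}. Lemma~\ref{lma:small} is close in spirit to results of Eldan, Wigderson and Wu~\cite{EWW} and of Samorodnitsky~\cite{Sam}. Lemma~\ref{lma:pin} is a form of the pinning lemma of Montanari~\cite{Mon} and of Raghavendra and Tan~\cite{RT}; compare also Austin~\cite{Aus}. Finally, Theorem~\ref{thm:main}\emph{a)} resembles the description by Birnbaum, Esary and Marshall~\cite{BEM} of the lifetimes of systems with exponential components.

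Two questions remain open here. We do not treat centerings $b_n$ that tend to $0$ or $1$. Also, our error terms are not explicit, so we do not obtain the non-asymptotic inequality conjectured in~\cite{FS}.

\section{Some elementary constructions}\label{s.examples}

From now on we write $p$ in place of $b_n$. All estimates are locally uniform in $p$, so the arguments apply unchanged when $b_n\to p$.

\subsection{Two kinds of tribes and a clock}

We prove the sufficiency in Theorem~\ref{thm:main}\emph{a)}. Index the bits by $\Z_n$, and let $m=\lceil C\log n\rceil$, where $C$ is so large that $\max\{p,1-p\}^m\le n^{-2}$. For large $n$ we may greedily choose $D\subset\Z_n$ of size $m$ whose distinct translates share at most one point. Let $x^{(i)}\in\{0,1\}^m$ be the word read by $x$ on $D+i$. Order words lexicographically, and set
$$
U_n(x):=n\min_i\Pr_p\big(w:w\succeq x^{(i)}\big),\qquad V_n(x):=n\min_i\Pr_p\big(w:w\preceq x^{(i)}\big).
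$$
Both are invariant under rotations. Moreover, $U_n$ is decreasing and $V_n$ is increasing in $x$. We claim that if $(q-p)\log n\to t$, then for $u,v>0$,
\begin{equation}\label{eq:poisson}
\Pr_q(U_n>u,\,V_n>v)\to\exp(-ue^{\alpha t}-ve^{-\beta t}).
\end{equation}

Indeed, $U_n\le u$ means that some $x^{(i)}$ lies in a top segment $\mathcal W$ of the order, with $\Pr_p(\mathcal W)\sim u/n$. Let $k$ be maximal with $p^k\ge\Pr_p(\mathcal W)$. Then $\mathcal W$ consists of $k$ ones followed by a word from a top segment $\mathcal W'$ with $\Pr_p(\mathcal W')>p$. Membership in $\mathcal W'$ is decided by the first $j$ letters, except with a probability exponentially small in $j$. Hence $\Pr_q(\mathcal W')\sim\Pr_p(\mathcal W')$. As $(q/p)^k\to e^{\alpha t}$, we get $n\Pr_q(\mathcal W)\to ue^{\alpha t}$. The bottom segment is treated in the same way. Each translate of $D$ meets at most $m^2$ others, and two translates that meet both carry words from these segments with probability $O(n^{-2})$. The Chen--Stein bound~\cite{AGG} now gives~\eqref{eq:poisson}.

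Let $X_n=\alpha^{-1}\log U_n$, $Y_n=-\beta^{-1}\log V_n$ and $t_n=(n^{-1}\sum_ix_i-p)\log n$. Given a monotone contraction $\Theta$, define
$$
f_n:=\one\{\Theta(X_n+t_n,Y_n+t_n)-t_n\le0\}.
$$
The expression compared with $0$ is nondecreasing in $X_n,Y_n$ and nonincreasing in $t_n$. Thus $f_n$ is monotone and transitive. Under $\Pr_{p+t/\log n}$, the triple $(X_n,Y_n,t_n)$ converges in distribution to $(X-t,Y-t,t)$. Hence $\Pr_{p+t/\log n}(f_n=1)\to\Pr(\Theta(X,Y)\le t)$ at continuity points, as required.

\subsection{The Gaussian scale}

We prove Theorem~\ref{thm:main}\emph{b)}. Let $N_n$ be the number of ones in $\eta_{T_n}$. It depends only on the relative order of the $\xi_i$. It is therefore independent of the order statistics $\xi_{(k)}$, and $T_n=\xi_{(N_n)}$. We have $\E(\xi_{(k)}-k/n)^2\le C/n$, and $\sqrt n(\xi_{(k)}-k/n)$ tends to the centered Gaussian of variance $p(1-p)$ when $k/n\to p$. So if $\sqrt n(T_n-p)$ converges to $\mu$, then $(N_n-np)/\sqrt n$ is tight, and $\mu$ is the convolution of any of its limit points with this Gaussian.

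Conversely, given a probability measure $\nu$, choose a nondecreasing $h:(0,\infty)\to\R$ that maps the unit exponential law to $\nu$. Let
$$
f_n:=\one\Big\{\sum_ix_i\ge np+\sqrt n\,h(U_n)\Big\}.
$$
This function is monotone and transitive. The variables $U_n(\eta_q)$ for $q=p\pm n^{-1/4}$ are ordered, and by~\eqref{eq:poisson} both are asymptotically unit exponential. So $U_n(\eta_q)$ varies by $o(1)$ in probability between these two densities. It follows that $(N_n-np)/\sqrt n$ converges to $\nu$, and the previous paragraph completes the proof.

\section{Random restrictions}\label{s.restrictions}

We write $\Ent(h)=\E[h\log h]-\E h\log\E h$ and $\phi(z)=z\log z-z+1$, and $D(\cdot\|\cdot)$ denotes relative entropy. We freely use the Margulis--Russo formula, the inequalities of Harris, Poincar\'e, Hoeffding and Bernstein, and the subadditivity of $\Ent$ over independent coordinates. We also need the biased edge-isoperimetric inequality (see~\cite[Section~1.3]{EKL}): for every increasing event $\mathcal A$ and every $q\in(0,1)$,
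\begin{equation}\label{eq:iso}
\iota(q)\Inf^q(\one_{\mathcal A})\ge\iota(\Pr_q(\mathcal A)).
\end{equation}

\subsection{The splitting proposition}

We first replace a Boolean function by a smoother one.

\begin{lma}\label{lma:smooth}
Let $f$ be a monotone Boolean function and let $0<\sigma\le\frac12$. Obtain $x'$ from $x$ by resampling each bit with probability $\sigma$ according to $\Pr_p$, and let $g(x)=\E[f(x')|x]$. Then $g$ is increasing, and with $q'=p+(1-\sigma)(q-p)$,
\begin{gather*}
\E_qg=\E_{q'}f,\qquad\Inf_i^q(g)=(1-\sigma)\Inf_i^{q'}(f),\\
\sum_i(D_ig)^2\le C(p)/\sigma,\qquad\E_q[g(1-g)]\le2\sigma\Inf^q(g).
\end{gather*}
\end{lma}

\begin{proof}
We have $D_ig(x)=(1-\sigma)\E[D_if(x')|x]$, and the identities are immediate. Given $x$, the bits of $x'$ are independent with variances at least $c\sigma$. Bessel's inequality then gives the first bound. For the second, let $x''$ be a conditionally independent copy of $x'$. Changing $x'$ into $x''$ one bit at a time shows that
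$2\E_q[g(1-g)]=\Pr(f(x')\ne f(x''))\le2\sigma\Inf^{q'}(f)$.
\end{proof}

The following setting is in force until the end of Section~\ref{s.blocks}. Fix $M\ge0$ and $A\ge1$. We are given a sequence of increasing functions $g$ from finite cubes to $[0,1]$, and numbers $L$ tending to infinity along the sequence. Let $t$ be uniform on $[-M,M]$ and independent of all else, with $t=0$ if $M=0$. Let $x=\eta_{p+t/L}$ and $\Delta_i=D_ig(x)$. We assume that
\begin{equation}\label{eq:hyp}
\sum_i\Delta_i^2\le AL\ \text{ always},\qquad\sum_i\EE\Delta_i\le AL,\qquad\max_i\EE\Delta_i\le e^{-(1-o(1))L}.
\end{equation}
Constants $c,C$ depend only on $p,M,A$, and $c_\eps,C_\eps$ may depend on $\eps$ as well.

For $C\le S\le L$, let $\varrho_S$ be the law of the path $(\one\{\xi_j\le p+t'/S\})_{|t'|\le M}$. Let $\varrho_\infty$ be the law of a constant path which equals $1$ with probability $p$. Then
\begin{equation}\label{eq:mix}
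\varrho_L=\tfrac SL\,\varrho_S+\big(1-\tfrac SL\big)\varrho_\infty.
\end{equation}

\begin{df}
In the {\bf restriction at scale $S$}, each bit is independently \emph{free} with probability $S/L$, and is otherwise \emph{frozen} at a value drawn from $\Pr_p$. Free bits follow independent paths $x_j(\cdot)$ of law $\varrho_S$, and $x$ is the configuration at time $t$.
\end{df}

By~\eqref{eq:mix}, the law of $(t,x)$ is the same at all scales. A restriction at scale $s<S$ is obtained from one at scale $S$ by restricting again, with $(S,s)$ in place of $(L,S)$. We write $P$ and $E$ for probability and expectation over $t$ and the free paths, given the restriction. The symbol $\EE$ also averages over the restriction. The restricted function is denoted by $g^*$.

\begin{prop}\label{prop:split}
Let $\eps>0$. Suppose that $s$ is large enough, and then that $L$ is large enough. Jointly with the restriction at scale $s$, one can choose a partition of the free bits into $V^+$ and $V^-$, and for $|t|\le M$ weights $c_{i,t}:\{0,1\}^{V^\pm}\to[0,\infty)$, $i\in V^\pm$, with the following properties. Here $r=p+t/s$ and $\Bad_t(\varphi):=\sum_i\E_r[c_{i,t}(D_i\varphi)^2]$.
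\begin{enumerate}
\item For all $|t|\le M$ and all increasing $\varphi$ with values in $[0,1]$,
\begin{align*}
s^{-1}\Inf^r(\varphi)&\ge\alpha\Ent_r(1-\varphi)-\eps-\Bad_t(\varphi)&&\text{if $\varphi$ is defined on $\{0,1\}^{V^+}$},\\
s^{-1}\Inf^r(\varphi)&\ge\beta\Ent_r(\varphi)-\eps-\Bad_t(\varphi)&&\text{if $\varphi$ is defined on $\{0,1\}^{V^-}$}.
\end{align*}
\item $\EE\,\Bad_t(g^*)\le\eps$, where $\EE$ includes the average over $t$.
\item For each measurable $a:[-M,M]\to[0,1]$, the variance of $E[a(t)g(x)]$ is at most $\eps$.
\end{enumerate}
\end{prop}

\subsection{Changing the scale}

Let $\Psi$ be a function of $(t,x)$ with values in $[0,1]$, and let $u=E\Psi$. Let $u^{j,0}$ and $u^{j,1}$ be the values of $u$ after the free bit $j$ is frozen at $0$ and at $1$. For a function $\Phi$, write $B_\Phi(z,u)=\Phi(z)-\Phi(u)-\Phi'(u)(z-u)$. Then
\begin{equation}\label{eq:deriv}
S\frac d{dS}\EE\,\Phi(u)=-\EE\sum_{j\text{ free}}\big[pB_\Phi(u^{j,1},u)+(1-p)B_\Phi(u^{j,0},u)\big].
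\end{equation}
To see this, note that $S$ enters in two ways. Differentiating the probability of being free contributes $\Phi(u)-p\Phi(u^{j,1})-(1-p)\Phi(u^{j,0})$ for each free $j$. Since $S\partial_S\varrho_S=\varrho_\infty-\varrho_S$, differentiating the law of the path contributes $\Phi'(u)\big(pu^{j,1}+(1-p)u^{j,0}-u\big)$. Restrictions with $u=0$ contribute nothing.

Suppose that $u>0$, and set
$$
\nu=(\Psi/u)P,\qquad\lambda=\log(1/u),\qquad\ell_j=p\,\phi(u^{j,1}/u)+(1-p)\,\phi(u^{j,0}/u).
$$
Let $h_j$ be the density of the path of $j$ under $\nu$, with respect to $\varrho_S$. On the two constant paths it equals $u^{j,1}/u$ and $u^{j,0}/u$. These paths have probabilities $p-M/S$ and $1-p-M/S$, so $h_j\le(u^{j,0}+u^{j,1})/u\le C$. Since $\sum_j\int\phi(h_j)\,d\varrho_S\le D(\nu\|P)\le\lambda$, we obtain
\begin{equation}\label{eq:shearer}
\sum_{j\text{ free}}\ell_j\le(1+C/S)\lambda.
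\end{equation}

The first consequence is that influences stay small, with the right exponent.

\begin{lma}\label{lma:small}
For each $\eps>0$ there is $\kappa\in(0,1)$ such that, for $L$ large and $C_\eps\le S\le L$,
$$
\EE\sum_{i\text{ free}}(E\Delta_i)^{1+\kappa}\le AS\,e^{-(1-\eps)\kappa S}.
$$
\end{lma}

\begin{proof}
Take $\Psi=\Delta_i$ and $\Phi(z)=z^{1+\kappa}$. Comparing second derivatives gives $B_\Phi(zu,u)\le\kappa(1+C\kappa)u^{1+\kappa}\phi(z)$ for $0\le z\le C$. Now let $\kappa$ vary with the scale according to
$$
S\kappa'(S)=-\kappa(1+C\kappa)(1+C/S).
$$
By~\eqref{eq:deriv} and~\eqref{eq:shearer}, $\EE\,u^{1+\kappa(S)}$ is nondecreasing in $S$. At $S=L$ it equals $(\EE\Delta_i)^{1+\kappa(L)}$. The differential equation is linear in $C+1/\kappa$, and gives
$$
\kappa(L)\ge\frac{\kappa(S)\,S\,e^{-C/S}}{(1+C\kappa(S))\,L}.
$$
Start it from a small value $\kappa$ at a large scale $S$. By~\eqref{eq:hyp}, we get $\EE\,u^{1+\kappa}\le e^{-(1-\eps)\kappa S}\,\EE\Delta_i$. The variable $u$ is independent of the event that $i$ is free, so the lemma follows by summing over $i$.
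\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}\emph{c)}]
Take $\Psi=a(t)g(x)$ and $\Phi(z)=z^2$. Here $u^{j,0}\le u\le u^{j,1}\le u^{j,0}+E\Delta_j$. By~\eqref{eq:deriv} and Lemma~\ref{lma:small}, the variance of $u$ has derivative at least $-Ae^{-cS}$ in $S$. It vanishes at $S=L$, so it is at most $Ce^{-cs}$ at scale $s$.
\end{proof}

\subsection{A scale with product structure}

Henceforth $i,j,k$ range over free bits. Bits with $\Delta_i\equiv0$ play no role and are ignored. Write $u_i,\nu_i,\lambda_i,\ell_{ij}$ for the objects above when $\Psi=\Delta_i^3$. Define
$$
v_{ij}=\nu_i(x_j(0)=1)-p,\qquad\kl_{ij}=D(\Pr_{p+v_{ij}}\|\Pr_p),\qquad d_{ij}=\int\min\{1,\Delta_j/\Delta_i\}\,d\nu_i,
$$
where $\kl_{ij}$ refers to a single bit, and let $v_i=(v_{ij})_j$. Let $\pi_i$ be $P$ reweighted by a function of $x(0)$, so that the bits $x_j(0)$ are independent with means $p+v_{ij}$. Then
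\begin{equation}\label{eq:kl}
2v_{ij}^2\le\kl_{ij}\le Cv_{ij}^2,\qquad 0\le D(\nu_i\|\pi_i)\le\lambda_i-\sum_j\kl_{ij}.
\end{equation}

Let $\Sigma_m=\sum_i\Delta_i^m$. Given $(t,x)$, the bits are free independently, with probabilities at most $CS/L$. So~\eqref{eq:hyp} yields
\begin{equation}\label{eq:moments}
\EE\,\Sigma_1\le AS,\qquad\EE[\Sigma_1\Sigma_2]\le CS^2,\qquad\EE\,\Sigma_2^3\le CS^3.
\end{equation}

\begin{lma}\label{lma:pin}
At every scale, $|v_{ij}|\le Cd_{ij}$ and
\begin{equation}\label{eq:levels}
\EE\sum_{i,j}u_id_{ij}\le CS^2,\qquad\EE\sum_iu_i\lambda_i\le CS^2.
\end{equation}
Moreover, there is a scale $S\in[\sqrt L,L]$ at which
\begin{equation}\label{eq:pin}
\EE\sum_iu_i\Big(\lambda_i-\sum_j\kl_{ij}\Big)\le CS^2/\log L.
\end{equation}
\end{lma}

\begin{proof}
We have $u_id_{ij}=E[\Delta_i^2\min\{\Delta_i,\Delta_j\}]$, so the first bound in~\eqref{eq:levels} follows from~\eqref{eq:moments}. Since $g$ is increasing, $|D_iD_jg|$ is at most both $\max_{x_j}\Delta_i$ and $\max_{x_i}\Delta_j$. These two maxima are attained together at one of the four values of $(x_i,x_j)$. Therefore
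$$
E|D_j(\Delta_i^3)|\le Cu_id_{ij}.
$$
In particular the density $h_j$ belonging to $\nu_i$ satisfies $|h_j-1|\le Cd_{ij}$, and $|v_{ij}|\le Cd_{ij}$.

Next, $u_i\lambda_i=\Ent(\Delta_i^3)+E\,\iota(\Delta_i^3)$, and $\iota(z^3)\le z$ on $[0,1]$. The entropy of a nonnegative function is at most its oscillation. We apply this to each bit given $t$, and then to $E[\Delta_i^3|t]$, using the Margulis--Russo formula. This gives
$$
\Ent(\Delta_i^3)\le(1+2M/S)\sum_jE|D_j(\Delta_i^3)|,
$$
and the second bound in~\eqref{eq:levels} follows.

Let $\mathcal E(S)=S^{-2}\,\EE\sum_iu_i\lambda_i$, so that $0\le\mathcal E\le C$. Each bit is free with probability $S/L$, independently of its own $u_i$. So~\eqref{eq:deriv} with $\Phi=\iota$ gives
$$
S\mathcal E'(S)=-S^{-2}\,\EE\sum_iu_i\Big(\lambda_i-\sum_j\ell_{ij}\Big).
$$
Integrating against $dS/S$ over $[\sqrt L,L]$, we find a scale at which~\eqref{eq:pin} holds with $\ell_{ij}$ in place of $\kl_{ij}$.

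Finally, $\kl_{ij}$ is given by the same formula as $\ell_{ij}$, with the values of $h_j$ on constant paths replaced by its averages over $\{x_j(0)=1\}$ and $\{x_j(0)=0\}$. These replacements change the arguments by at most $Cd_{ij}/S$. On bounded intervals,
$$
|\phi(z)-\phi(z')|^2\le C|z-z'|\max\{|z-1|,|z'-1|\}.
$$
Hence $|\kl_{ij}-\ell_{ij}|\le Cd_{ij}/\sqrt S$, and the total error is $O(S^{3/2})$ by~\eqref{eq:levels}.
\end{proof}

\section{Splitting the bits}\label{s.blocks}

In this section we prove parts~\emph{a)} and~\emph{b)} of Proposition~\ref{prop:split}. Fix a scale $S$ satisfying~\eqref{eq:pin}. Put $\bar r=p+t/S$ and $\bar x=(x_j-\bar r)_j$. Throughout, $o(\cdot)$ refers to $L\to\infty$ with all other parameters fixed.

\subsection{Links}

Call a family of events $(E_i)$ \emph{negligible} if $\EE\sum_iu_i\nu_i(E_i)=o(S)$. Call a set $I$ of bits negligible if $\EE\sum_{i\in I}u_i=o(S)$. Both may depend on the restriction. Since $u_i\le E\Delta_i$, Lemma~\ref{lma:small} shows that
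\begin{equation}\label{eq:lowlevel}
\{i:\lambda_i<(1-\eps)S\}\ \text{ is negligible for every }\eps>0.
\end{equation}

Let $\delta=(\log L)^{-1/2}$ and $\Typ_i=\{d\nu_i/d\pi_i\le e^{\delta S}\}$. Markov's inequality gives $\nu_i(\Typ_i^c)\le(D(\nu_i\|\pi_i)+1)/(\delta S)$. So $(\Typ_i^c)$ is negligible, by~\eqref{eq:kl} and~\eqref{eq:pin}.

Under $\pi_i$ and given $t$, the coordinates of $\bar x$ are independent, with means $(1+O(1/S))v_{ij}$. Suppose that $\lambda_i=O(S)$, so that $\|v_i\|_2^2=O(S)$, and that $\theta$ is a vector with $\|\theta\|_2^2=O(S)$. Hoeffding's inequality then gives, for large $L$,
\begin{equation}\label{eq:conc}
\nu_i\big(\Typ_i\cap\{|\langle\theta,\bar x-v_i\rangle|>\delta^{1/3}S\}\big)\le2e^{\delta S-\Omega(\delta^{2/3}S)}\le S^{-2}.
\end{equation}

\begin{lma}\label{lma:link}
Fix $K,\gamma>0$ and a negligible family $(E_j)$. Say that $i$ is \emph{linked} to $j$, and write $i\to j$, if the event
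$$
\mathcal L_{ij}:=\big(\Typ_i\cap\Typ_j\cap\{\Delta_j\ge\Delta_i/S\}\big)\setminus E_j
$$
has $\nu_i$-measure at least $1/S$.
\begin{enumerate}
\item Outside a negligible set, every $i$ with $\lambda_i\le KS$ satisfies $\sum_{j:\,i\to j}\kl_{ij}\ge\lambda_i-\gamma S$.
\item For large $L$, if $i\to j$ and $\lambda_j\ge\lambda_i-\gamma S$, then $\|v_i-v_j\|_2^2\le2\gamma S$.
\end{enumerate}
\end{lma}

\begin{proof}
\emph{a)} By~\eqref{eq:pin}, it suffices to show that $\EE\sum u_i\kl_{ij}=o(S^2)$, where the sum is over unlinked pairs with $\lambda_i\le KS$. Fix $\eta,\zeta>0$. Pairs with $|v_{ij}|<\eta$ have $\kl_{ij}\le C\eta\,d_{ij}$, and so contribute at most $C\eta S^2$.

For each $i$ there are at most $KS/\eta^2$ other values of $j$, by~\eqref{eq:kl}, and these have $d_{ij}\ge c\eta$. Let $F_{ij}=\Typ_i^c\cup\Typ_j^c\cup E_j$. For an unlinked pair, the complement of $F_{ij}$ contributes at most $2/S$ to $d_{ij}$. So for large $L$,
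$$
c\eta\,u_i\le E\big[\Delta_i^2\min\{\Delta_i,\Delta_j\}\one_{F_{ij}}\big]\le\zeta E\Delta_i+\zeta^{-3}E\big[\Delta_i^3\Delta_j^3\one_{F_{ij}}\big].
$$
Let $Z=\sum_j\Delta_j^3(2\cdot\one_{\Typ_j^c}+\one_{E_j})$. Then $\sum_{i,j}\Delta_i^3\Delta_j^3\one_{F_{ij}}\le\Sigma_2Z$. Also $Z\le3\Sigma_2$ and $\EE Z=o(S)$, so
$$
\EE[\Sigma_2Z]\le\big(3\,\EE\Sigma_2^3\cdot\EE Z\big)^{1/2}=o(S^2).
$$
As $\kl_{ij}\le C$, these pairs contribute at most $CK\zeta\eta^{-3}S^2+o(S^2)$. Now let $L\to\infty$, then $\zeta\to0$, and then $\eta\to0$.

\emph{b)} On $\mathcal L_{ij}$ we have
$$
\frac{d\pi_i}{dP}\ge e^{-\delta S}\frac{d\nu_i}{dP},\qquad\frac{d\pi_j}{dP}\ge e^{-\delta S}\frac{\Delta_j^3}{u_j}\ge e^{-(\delta+\gamma)S}S^{-3}\frac{d\nu_i}{dP}.
$$
Hence $\int\sqrt{d\pi_i\,d\pi_j}\ge e^{-\gamma S/2-o(S)}$. This integral is a product of Hellinger affinities of Bernoulli laws, and is therefore at most $\exp(-\frac12\|v_i-v_j\|_2^2)$.
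\end{proof}

\subsection{Blocks}

Let $\psi_q(z)=\log\E_qe^{z(x_1-q)}$, and for a vector $\theta$ let $\psi_q(\theta)=\sum_j\psi_q(\theta_j)$. The next lemma gives each block two linear tests, one increasing and one decreasing. Passing both is rare, yet the bits of the block have little effect unless both are passed.

\begin{lma}\label{lma:blocks}
Fix $\eps\in(0,\frac1{100})$ and $K\ge1$. For large $L$, the free bits can be partitioned into a remainder $B_0$ and blocks $B$ as follows. Each block has numbers $\lambda_B\in[S/2,KS]$ and $h_B^\pm$, and vectors $\theta_B^+\ge0\ge\theta_B^-$ supported on $B$, such that
$$
\|\theta_B^\pm\|_\infty\le C_\eps,\qquad\|\theta_B^\pm\|_2^2+|h_B^\pm|\le C_\eps\lambda_B,\qquad h_B^++h_B^--2\eps\lambda_B\ge(1-7\eps)S.
$$
Say that $i$ \emph{fails} at $(t,x)$ if $i\in B_0$, or if $i\in B$ and $\langle\theta_B^\pm,\bar x\rangle-\psi_p(\theta_B^\pm)<h_B^\pm$ for one of the signs. Then
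\begin{equation}\label{eq:fail}
\EE\sum_i\Delta_i^3\,\one\{i\text{ fails}\}\le CS/K+o(S).
\end{equation}
\end{lma}

\begin{proof}
Let $\gamma\le\eps$ be small in terms of $\eps$ and $K$, with $K/\gamma$ an integer. For each bit $k$ let
$$
W_k=\{j:\|v_j-v_k\|_2^2\le2\gamma S\}.
$$
Call $k$ a \emph{root} if $(1-\eps)S\le\lambda_k\le KS$ and $\sum_{j\in W_k}\kl_{kj}\ge\lambda_k-\gamma S$. Define
$$
\theta^k_j=\logit\big(p+(1-\eps)v_{kj}\big)-\logit p,
$$
where $\logit q=\log\frac q{1-q}$. This is a $C_\eps$-Lipschitz function of $v_{kj}$ which vanishes at $0$. Let $\theta^{k,+}$ and $\theta^{k,-}$ retain the positive and the negative entries of $\theta^k$. A root $k$ \emph{serves} $i$ with slack $z$ if $\langle\theta^{k,\pm},v_i-v_k\rangle\ge-z$ for both signs.

\emph{Most bits are served.} We claim, for $m=0,1,\ldots,K/\gamma$, that outside a negligible set every $i$ with $\lambda_i\le m\gamma S$ is served by some root with slack $2m\delta^{1/3}S$. For $m=0$ this follows from~\eqref{eq:lowlevel}.

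Assume the claim for $m$. For each $j$ with $\lambda_j\le m\gamma S$ that is served in this sense, choose a root $k(j)$ serving it. Let $E_j$ be the event that $|\langle\theta^{k(j),\pm},\bar x-v_j\rangle|>\delta^{1/3}S$ for one of the signs. For the other $j$ with $\lambda_j\le m\gamma S$, let $E_j$ be the whole space. For all remaining $j$, let $E_j=\emptyset$. This family is negligible, by~\eqref{eq:conc} and the induction hypothesis.

Consider $i$ with $(1-\eps)S\le\lambda_i\le(m+1)\gamma S$ for which the conclusion of Lemma~\ref{lma:link}\emph{a)} holds. There are two cases.

Suppose that $i\to j$ for some $j$ with $\lambda_j\le m\gamma S$. Then $E_j$ is not the whole space, so $k(j)$ is defined. By~\eqref{eq:conc}, some point of $\mathcal L_{ij}$ satisfies $|\langle\theta^{k(j),\pm},\bar x-v_i\rangle|\le\delta^{1/3}S$ for both signs. This point is not in $E_j$. Hence $k(j)$ serves $i$ with slack $2(m+1)\delta^{1/3}S$.

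Otherwise, Lemma~\ref{lma:link}\emph{b)} shows that every $j$ with $i\to j$ lies in $W_i$. Then $i$ is a root, and it serves itself. This proves the claim.

\emph{Disjoint blocks.} Choose a maximal family $\mathcal K$ of roots whose sets $W_k$ are disjoint. For $k\in\mathcal K$, let $\theta_k^\pm$ be the restriction of $\theta^{k,\pm}$ to $W_k$. By~\eqref{eq:kl}, the part of $v_k$ outside $W_k$ has squared norm at most $\gamma S$. For every root $k'$, the set $W_{k'}$ meets $W_k$ for some $k\in\mathcal K$. For this $k$,
$$
\|v_{k'}-v_k\|_2+\|\theta^{k',\pm}-\theta_k^\pm\|_2\le C_\eps\sqrt{\gamma S}.
$$
Suppose that $\lambda_i\le KS$, and that either $i\in W_k$ or $i$ is served by this $k'$ as in the claim. The vectors $v_i,v_k,v_{k'}$ have norm at most $\sqrt{KS}$. So, by Cauchy--Schwarz and the choice of $\gamma$,
\begin{equation}\label{eq:served}
\langle\theta_k^\pm,v_i-v_k\rangle\ge-C_\eps\sqrt{\gamma K}\,S-o(S)\ge-\eps S/2.
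\end{equation}
Form one block $B\supseteq W_k$ for each $k\in\mathcal K$. Put each further bit with $\lambda_i\le KS$ into a block for which~\eqref{eq:served} holds, if there is one. All other bits go into $B_0$. Set
$$
\lambda_B=\lambda_k,\qquad\theta_B^\pm=\theta_k^\pm,\qquad h_B^\pm=\langle\theta_k^\pm,v_k\rangle-\psi_p(\theta_k^\pm)-\eps S.
$$
By~\eqref{eq:levels}, bits with $\lambda_i>KS$ contribute at most $CS/K$ to~\eqref{eq:fail}. The others contribute $o(S)$, by the claim, \eqref{eq:served} and~\eqref{eq:conc}.

Finally, $\theta_j^k(x_j-p)-\psi_p(\theta_j^k)$ is the log-likelihood ratio of $\Pr_{p+(1-\eps)v_{kj}}$ to $\Pr_p$. Concavity of the logarithm gives $\theta^k_jv_{kj}-\psi_p(\theta^k_j)\ge(1-\eps)\kl_{kj}$. Summing over $W_k$, we get $h_B^++h_B^-\ge(1-\eps)\lambda_k-3\eps S$. The stated bounds follow.
\end{proof}

\subsection{Proof of part \emph{b)}}

The error in~\eqref{eq:fail} is small only relative to $S$. A second restriction makes it small in absolute terms.

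Fix $\eps\in(0,\frac1{100})$, let $s$ be large, and apply Lemma~\ref{lma:blocks} with $K=s^3$. Restrict further to scale $s$. Let $R$ be the set of bits that remain free, and put $\rho=s/S$ and $r=p+t/s$. For a block $B$, whose index we now omit, define
$$
\Gamma^\pm(x)=\sum_{j\in R}\big[\theta_j^\pm(x_j-r)-\psi_r(\theta^\pm_j)\big],\qquad l^\pm=\rho(h^\pm-\eps\lambda_B),
$$
and $N=\sum_{j\in R}\big[(\theta_j^+)^2+(\theta_j^-)^2\big]$. Note that $l^++l^-\ge(1-7\eps)s$. If $N>e^{\eps s/2}$, merge the block into $B_0$. Otherwise put
$$
\chi^\pm=\min\{1,(l^\pm-\Gamma^\pm)_+\},\qquad\chi_i=\max\{\chi^+,\chi^-\}\quad\text{for }i\in B\cap R.
$$
For $i\in B_0$ put $\chi_i=1$. The set $V^-$ consists of the free bits of the blocks with $l^->l^+$, and $V^+$ consists of all other free bits. This partition does not depend on $t$. The weights will be $c_{i,t}=C_\eps\chi_i^2$. We show that
\begin{equation}\label{eq:badsmall}
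\EE\sum_{i\in R}\Delta_i^2\chi_i^2\le Cs^{-1/2}+C_\eps e^{-c_\eps s}+o(1),
\end{equation}
which gives part~\emph{b)}.

Condition on the first restriction and on $(t,x)$. The events $\{j\in R\}$ are then independent, with probabilities $\rho\,\Pr_r(x_j)/\Pr_{\bar r}(x_j)=\rho(1+O(1/s))$. By Cauchy--Schwarz, \eqref{eq:moments} and~\eqref{eq:fail}, the bits that fail contribute to~\eqref{eq:badsmall} at most
$$
C\rho\big(AS\,(CS/K+o(S))\big)^{1/2}\le Cs^{-1/2}+o(1).
$$

Now suppose that $i\in B$ does not fail. The conditional mean of $\Gamma^\pm$ is
$$
\rho\,\frac{r(1-r)}{\bar r(1-\bar r)}\,\langle\theta^\pm,\bar x\rangle-\rho\big(1+O(C_\eps/s)\big)\psi_p(\theta^\pm)\ \ge\ \rho h^\pm-C_\eps\rho\lambda_B/s.
$$
Its summands are bounded by $C_\eps$, its variance is at most $C_\eps\rho\lambda_B$, and $\rho\lambda_B\ge s/2$. By Bernstein's inequality, $\Gamma^\pm\ge l^\pm$ except with probability $e^{-c_\eps s}$. By Markov's inequality, $N\le e^{\eps s/2}$ except with probability $C_\eps s^4e^{-\eps s/2}$. Both estimates survive conditioning on $i\in R$, which affects only one summand. So $\chi_i=0$ except with exponentially small probability. Since $\EE\sum_{i\in R}\Delta_i^2\le As$, this proves~\eqref{eq:badsmall}.

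\subsection{Proof of part \emph{a)}}

Fix $t$; all probabilities now refer to $\Pr_r$. Consider a block with $l^+\ge l^-$, so that $l^+\ge s/3$. Let $\varphi$ be an increasing function of its free bits, with values in $[0,1]$, and write $\Bad=\sum_i\E[\chi_i^2(D_i\varphi)^2]$. We claim that
\begin{equation}\label{eq:block}
\Ent(1+\eps-\varphi)\le\frac{1+C\eps}{\alpha s}\Inf^r(\varphi)+C_\eps\Bad.
\end{equation}

Let $m_0$ and $m_1$ be the least numbers with $\Pr(\varphi>m_0)\le\frac12$ and $\Pr(\varphi>m_1)\le e^{-(1-9\eps)s}$. Write $\varphi-m_0=\varphi_1+h_+-h_-$, where
$$
\varphi_1=(\varphi-m_1)_+,\qquad h_+=(\min\{\varphi,m_1\}-m_0)_+,\qquad h_-=(m_0-\varphi)_+.
$$
Applying~\eqref{eq:iso} to the level sets of $\varphi_1$ and integrating gives
\begin{equation}\label{eq:top}
\E\varphi_1\le\frac{\iota(r)}{(1-9\eps)s}\Inf^r(\varphi).
\end{equation}

We next show that $\E h_\pm^2\le C\Bad$. Let $Q^\pm=\{\Gamma^\pm\ge l^\pm-C_\eps\}$, with $C_\eps$ so large that $\chi^\pm$ equals $1$ at each point outside $Q^\pm$ and at all its neighbors. The event $Q^+$ is increasing and $Q^-$ is decreasing. Since $\E e^{\Gamma^\pm}=1$, we have $\Pr(Q^\pm)\le C_\eps e^{-l^\pm}$. Also $\sum_i(D_i\chi^\pm)^2\le N\one_{Q^\pm}$.

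Let $h$ be either of $h_\pm$, and let $(\chi,Q)$ be either of $(\chi^\pm,Q^\pm)$. Writing $x^i$ for $x$ with bit $i$ flipped, we have
$$
|D_i(h\chi)(x)|\le\chi(x^i)\,D_i\varphi(x)+h(x)\,|D_i\chi(x)|.
$$
The function $h\chi$ vanishes with probability at least $\frac12$, so $\E(h\chi)^2$ is at most twice its variance. Poincar\'e's inequality therefore gives
\begin{equation}\label{eq:cutoff}
\E h^2\le\E(h\chi)^2+\E[h^2\one_Q]\le C\Bad+Ce^{\eps s/2}\,\E[h^2\one_Q].
\end{equation}
In each of the following three cases we find $\E[h^2\one_Q]\le C_\eps e^{-\eps s}\,\E h^2$, so that the last term of~\eqref{eq:cutoff} can be absorbed.
\begin{itemize}
\item For the decreasing function $h_-$, take $Q=Q^+$ and use Harris' inequality.
\item For the increasing function $h_+$, if $l^-\ge\eps s$, take $Q=Q^-$ and use Harris' inequality.
\item For $h_+$, if $l^-<\eps s$, take $Q=Q^+$. Here $l^+\ge(1-8\eps)s$, while $\E h_+^2\ge e^{-(1-9\eps)s}\max h_+^2$ by the choice of $m_1$.
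\end{itemize}

To conclude, put $d=\varphi-m_0$ and $b=1+\eps-m_0\ge\eps$. The variational formula for entropy gives $\Ent(1+\eps-\varphi)\le\E[b\,\phi(1-d/b)]$. The integrand is at most $d^2/\eps$, and it is at most $d$ when $d\ge0$. Use the latter bound where $d\ge0$ and $h_+\le\eps\varphi_1$, and the former elsewhere. This gives
$$
\Ent(1+\eps-\varphi)\le(1+\eps)\E\varphi_1+C_\eps\E[h_+^2+h_-^2],
$$
and~\eqref{eq:block} follows from~\eqref{eq:top}.

For $B_0$, the bound~\eqref{eq:block} is immediate from $\Ent(1+\eps-\varphi)\le\operatorname{Var}(\varphi)/\eps$ and Poincar\'e's inequality. By subadditivity of entropy over the blocks, \eqref{eq:block} holds for every increasing $\varphi:\{0,1\}^{V^+}\to[0,1]$. Replacing $\Ent(1+\eps-\varphi)$ by $\Ent(1-\varphi)$ costs $O(\iota(\eps))$. We obtain the first inequality of part~\emph{a)}, with $C\iota(\eps)$ in place of $\eps$ and $c_{i,t}=C_\eps\chi_i^2$. The second follows by exchanging $0$ and $1$ in both the inputs and the output. Since $\eps$ is arbitrary, Proposition~\ref{prop:split} is proved.\qed

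\section{All limits are contractions}\label{s.limits}

We prove the necessity in Theorem~\ref{thm:main}\emph{a)}. Suppose that $(\log n)(T_n-p)$ converges to a law with distribution function $F$. Put $L=\log n$, and let $g$ be obtained from $f_n$ by Lemma~\ref{lma:smooth} with $\sigma=\tau/L$. For $M\ge1$, the Margulis--Russo formula gives $\sum_i\EE\Delta_i\le L/(2M)$. By transitivity, each $\EE\Delta_i$ is at most $L/n$. So~\eqref{eq:hyp} holds, with $A$ depending on $\tau$. Moreover $\iota(1-z)\le C\sqrt{z(1-z)}$, so $\EE\,\iota(1-g(x))\le C\sqrt\tau$.

For each $M=1,2,\ldots$, choose $\tau$ and then $\eps$ small, and then $s$ and $n$ large. Apply Proposition~\ref{prop:split}, using part~\emph{c)} for the indicators of the intervals $[j/M,(j+1)/M]$. By the inequalities of Markov and Chebyshev, we can fix an outcome of the restriction for each $M$ so that, as $M\to\infty$,
\begin{equation}\label{eq:seq}
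\E_rg^*\to F(t)\ \text{ at continuity points},\qquad\int_{-M}^M\mathrm{err}(t)\,dt\to0.
\end{equation}
Here $r=p+t/s$ and $\mathrm{err}(t)=\eps+\Bad_t(g^*)+\alpha\E_r\iota(1-g^*)$. The first statement follows from convergence of the local averages, since $\E_rg^*$ is monotone in $t$.

Write $x=(x^+,x^-)$, and let $G_t(x^-)$ be the average of $g^*$ over $x^+\sim\Pr_r$. By the Margulis--Russo formula and Proposition~\ref{prop:split}\emph{a)},
$$
\partial_tG_t\ge\alpha\,\iota(1-G_t)-e_t,\qquad\text{where }e_t=e_t(x^-)\ge0\text{ and }\E_re_t\le\mathrm{err}(t).
$$
Let $\Lambda(z)=\alpha^{-1}\log\log\frac1{1-z}$. Then $\Pr(X<\Lambda(z))=z$ and $\Lambda'(z)=1/(\alpha\,\iota(1-z))$. Let $\zeta:[-\infty,\infty]\to[0,1]$ be smooth and nondecreasing, with $\zeta'$ compactly supported in $\R$, and set
$$
\varphi_t=\zeta(\Lambda(G_t)-t).
$$
On a bounded interval of times we have $\partial_t\varphi_t\ge-C_\zeta e_t$. Also $\varphi_t$ is an increasing Lipschitz function of $G_t$. The weights for $V^-$ depend only on $x^-$, so Jensen's inequality gives $\Bad_t(\varphi_t)\le C_\zeta\Bad_t(g^*)$. The second inequality of Proposition~\ref{prop:split}\emph{a)} now yields
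\begin{equation}\label{eq:ode}
\frac d{dt}\E_r\varphi_t=\E_r\partial_t\varphi_t+\frac1s\Inf^r(\varphi_t)\ge\beta\Ent_r(\varphi_t)-C_\zeta\,\mathrm{err}(t).
\end{equation}

The law of $\Lambda(G_t)$ on $[-\infty,\infty]$ is stochastically increasing in $t$. By Helly's theorem, along a subsequence it converges for every $t$, say to the law of $\Lambda_t$. Let $H_z(t)=\Pr(\Lambda_t-t>z)$. Integrate~\eqref{eq:ode}, let $M\to\infty$, and then let $\zeta$ increase to $\one_{(z,\infty]}$. We get
$$
H_z(t')-H_z(t)\ge\beta\int_t^{t'}\iota(H_z(u))\,du\qquad\text{for all }t<t'\text{ and all }z.
$$
It follows that
$$
k(z,t):=-\beta^{-1}\log\log\frac1{H_z(t)}-t\ \in[-\infty,\infty]
$$
is nondecreasing in $t$. It is clearly nonincreasing in $z$, and $H_z(t)=\Pr(Y-t\le k(z,t))$. Take $X$ independent of $\Lambda_t$. At continuity points of $F$, \eqref{eq:seq} gives
\begin{equation}\label{eq:rep}
F(t)=\Pr(X<\Lambda_t)=\E[H_{X-t}(t)]=\Pr\big(Y-t\le k(X-t,t)\big).
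\end{equation}

Define $\Theta(x,y)=\inf\{t:y-t\le k(x-t,t)\}$. The condition in braces is preserved when $t$ increases, and when $x$ or $y$ decreases. It is also preserved when $x$, $y$ and $t$ all increase by the same amount. Hence $\Theta$ is nondecreasing and $\Theta(x+h,y+h)\le\Theta(x,y)+h$ for $h\ge0$. By~\eqref{eq:rep}, $\Theta(X,Y)$ has distribution function $F$. In particular $\Theta$ is finite somewhere, and hence everywhere. This completes the proof of Theorem~\ref{thm:main}.\qed

\begin{remark}
Transitivity was used only to verify the last condition in~\eqref{eq:hyp}. The same conclusion holds for all monotone functions with $\max_i\int_0^1\Inf_i^q(f_n)\,dq\le n^{-1+o(1)}$.
\end{remark}

\section{Tribes are extremal}\label{s.constants}

Both remaining theorems reduce to an inequality in the unit square. It says that mixing the two kinds of tribes does not help.

\begin{lma}\label{lma:plane}
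Let $k\ge1\ge\kappa>0$ and $\Phi(y)=\min\{1-(1-y)^k,\,y^\kappa\}$. If $G:[0,1]\to[0,1]$ is nonincreasing with mean $y$, then
$$
\int_0^1\big(1-(1-G(w))^k\big)\,d(w^\kappa)\ge\Phi(y).
$$
\end{lma}

\begin{proof}
The ratio $\iota(y)/\iota(1-y)$ is nonincreasing on $(0,1)$. Indeed, its logarithmic derivative is $\frac1y+\frac1{1-y}-\frac1{\iota(y)}-\frac1{\iota(1-y)}$, and $\iota(y)\le1-y$.

We deduce that $y\Phi'(y)\ge\kappa\Phi(y)$ for both one-sided derivatives. On the branch $y^\kappa$ this is an equality. On the other branch let $z=1-(1-y)^k$, so that $y\le z\le y^\kappa$. Then $k=\log(1-z)/\log(1-y)$, and
$$
\frac{y\Phi'(y)}{\Phi(y)}=\frac{\iota(y)\,\iota(1-z)}{\iota(1-y)\,\iota(z)}\cdot\frac{\log z}{\log y}\ge\kappa.
$$

We may assume that $G$ is a step function with values in $(0,1)$. Let $m(w)\ge G(w)$ be its mean over $[0,w]$. Since $\Phi$ is concave and $\Phi(0)=0$, for almost every $w$ we have
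$$
\frac d{dw}\big[w^\kappa\Phi(m)\big]=w^{\kappa-1}\big[\kappa\Phi(m)-(m-G)\Phi'(m)\big]\le\kappa w^{\kappa-1}\Phi(m)\frac Gm\le\kappa w^{\kappa-1}\Phi(G).
$$
Integrate over $[0,1]$ and use $\Phi(G)\le1-(1-G)^k$.
\end{proof}

Take $k=e^{\alpha h}$ and $\kappa=e^{-\beta h}$, and differentiate at $h=0$. We find that for any random variable $G$ taking finitely many values in $[0,1]$,
\begin{equation}\label{eq:perimeter}
\alpha\,\E\,\iota(1-G)+\beta\int_0^1\iota\big(\Pr(G>z)\big)\,dz\ge J_p(\E G).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:KKL}]
For $p=\frac12$, any Boolean function can be replaced by a monotone one with the same mean and no larger influences~\cite{BL,KKL}. So let $f$ be monotone. To prove part~\emph{a)}, consider a sequence of such functions with $L\to\infty$. We may assume that their means converge to some $y$, and that $\Inf^p(f)\le CL$.

Suppose first that $0<y<1$. Let $g$ be given by Lemma~\ref{lma:smooth} with $\sigma=\tau/L$, and apply Proposition~\ref{prop:split} with $M=0$. Let $G(x^-)$ be the average of $g^*$ over $x^+$. For an integer $N$ and $0\le j<N$, put $G_j=\min\{1,(NG-j)_+\}$. By monotonicity,
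$$
\Inf^p(g^*)=\E_p\Inf^p\big(g^*(\cdot,x^-)\big)+\frac1N\sum_j\Inf^p(G_j).
$$
At each point at most one $G_j$ lies strictly between $0$ and $1$. Also $\E_pG_j$ is the average of $\Pr_p(G>z)$ over $z\in[j/N,(j+1)/N]$. By concavity of $\iota$,
$$
\frac1N\sum_j\Ent_p(G_j)\ge\int_0^1\iota\big(\Pr_p(G>z)\big)\,dz-\frac1N.
$$
Apply Proposition~\ref{prop:split}\emph{a)} to each $g^*(\cdot,x^-)$ and each $G_j$, and then use~\eqref{eq:perimeter}. This gives
$$
\frac1s\Inf^p(g^*)\ge J_p(\E_pg^*)-\alpha\,\E_p\iota(1-g^*)-\frac\beta N-2\eps-N^2\Bad_0(g^*).
$$
The expectation of the left side is $\Inf^p(g)/L\le\Inf^p(f)/L$. On the right, $\E_pg^*$ has mean $\E_pf$ and variance at most $\eps$, and the second term has expectation $O(\sqrt\tau)$. Let $L\to\infty$, then $\eps\to0$, and finally $N\to\infty$ and $\tau\to0$. We obtain $\liminf\Inf^p(f)/L\ge J_p(y)$.

Suppose next that $y=0$. Choose $c>0$ so small that $J_p(1-e^{-c})=\alpha ce^{-c}$. Take the OR of $\lfloor c/\E_pf\rfloor$ copies of $f$ on disjoint sets of bits. Its influences are at most $e^{-L}$, and its mean tends to $1-e^{-c}$. Its total influence is asymptotic to $ce^{-c}\Inf^p(f)/\E_pf$. The previous case gives $\Inf^p(f)\ge(1-o(1))\,\alpha L\,\E_pf$. This is the desired bound, since $J_p(z)\sim\alpha z$ as $z\to0$. The case $y=1$ follows by exchanging $0$ and $1$.

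For part~\emph{b)}, we may assume that all influences are at most $C\log n/n$. Then part~\emph{a)} applies with $L=(1-o(1))\log n$.

Finally, consider the OR of $\lfloor cp^{-k}\rfloor$ disjoint ANDs of $k$ bits, as $k\to\infty$. Its mean tends to $y=1-e^{-c}$. Its influences are all equal, and its total influence is asymptotic to $kce^{-c}/p\sim\alpha\,\iota(1-y)\log n$. The reversed construction gives $\beta\,\iota(y)$. Hence $J_p(y)$ cannot be improved in either part.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Let $b_n$ be the median of $T_n$. For monotone transitive functions we have, by~\cite{Tal,FK} (see~\cite[Theorem~1.4]{Ros}),
\begin{equation}\label{eq:FK}
\frac d{dq}\E_qf_n\ge\frac{c\log n}{q(1-q)\log\frac2{q(1-q)}}\,\E_qf_n\,(1-\E_qf_n).
\end{equation}
Thus $(\log n)(T_n-b_n)$ is tight, and $w_\eps(f_n)=o(1/\log n)$ if $b_n$ tends to $0$ or $1$.

Suppose that $b_n\to p\in(0,1)$. By Theorem~\ref{thm:main}, any subsequential limit $F$ is the distribution function of some $\Theta(X,Y)$. For $h\ge0$,
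$$
F(t+h)\ge\Pr\big(\Theta(X-h,Y-h)\le t\big).
$$
Let $G(w)$ be the conditional probability of $\{\Theta(X,Y)\le t\}$ given that $Y$ equals its $w$-quantile. Then the right side is the integral in Lemma~\ref{lma:plane}, with $k=e^{\alpha h}$ and $\kappa=e^{-\beta h}$. Hence
$$
F(t+h)\ge\min\Big\{1-\big(1-F(t)\big)^{e^{\alpha h}},\ F(t)^{e^{-\beta h}}\Big\}.
$$
If $F(t)\ge\eps$ and $F(t+h)\le1-\eps$, this forces $h\le c_\eps\max\{1/\alpha,1/\beta\}$. The upper bound in part~\emph{a)} follows. Equality is attained by the construction of Section~\ref{s.examples}, with $\Theta(x,y)=x$ or $\Theta(x,y)=y$. Part~\emph{b)} follows by passing to subsequences, since the maximum of $\iota$ is $1/e$.
\end{proof}

\end{document}
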